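\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lessapprox}
\newcommand{\J}[1]{\langle #1\rangle}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\W}{\mathcal{W}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Sharp well-posedness for 2D-SP]{Global well-posedness in $L^2$ and non-uniqueness below $L^2$ for the Schr\"odinger-Poisson system in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Sobolev spaces in which the Schr\"odinger-Poisson system in $\R^2$ is well-posed. No neutrality or moment condition is imposed, and the interaction may have either sign. For $s\ge0$ the system is globally well-posed in $H^s$, with unconditional uniqueness. For every $s<0$, each element of a dense subset of $H^s$ is the initial value of two different solutions, both of which are limits of solutions with Schwartz data. The first result rests on a commutator estimate for the density, and the second on an infinite chain of instabilities running from high to low frequencies.
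\end{abstract}
\maketitle

\section{Introduction}
This article deals with the Cauchy problem
\begin{equation}\label{SP}\tag{SP}
\left\{\begin{aligned}
&i\partial_tu+\tfrac12\Delta u=\lambda Pu,\qquad (t,x)\in\R^{1+2},\\
&P=-\frac1{2\pi}\int_{\R^2}\Big(\log\frac{|x-y|}{|y|}\Big)|u(t,y)|^2dy,\\
&u(0)=u_0,
\end{aligned}\right.
\end{equation}
where $\lambda\in\R\setminus\{0\}$. Here $P$ solves $-\Delta P=|u|^2$ and is normalized by $P(0)=0$. This formula was introduced by Masaki \cite{Ma1} in order to dispense with the neutrality condition. It differs from the Newtonian potential by a function of time whenever the latter is finite.

Let us recall what is known. By \cite[Theorem 1.1]{Ma1}, data in $H^s$ with $s>2$ have a unique time-local solution, which depends continuously on the data in the weaker norm $H^{s-1}$. It is remarked there that existence holds for $s>1$. Global well-posedness was then obtained in \cite{Ma2} in the energy space $\{u\in H^1:\sqrt{\log\J x}\,u\in L^2\}$. The method of \cite{Ma2} has been extended to other growing kernels \cite{Ma3} and to additional local nonlinearities \cite{SYZ}, always in weighted subspaces of $H^1$. We know of no global result without a weight, and of no result below $H^1$.

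The obstacle is the logarithmic growth of $P$. For two $L^2$ solutions, $(P_1-P_2)u_1$ need not lie in $L^2$, so their difference cannot be estimated in the usual way. We compare densities instead. The unbounded part of $P_1-P_2$ then appears only inside a commutator, and this commutator is bounded.

We use the following notation: $p=-i\nabla$, $\hat\sigma(\xi)=\int e^{-i\xi\cdot x}\sigma\,dx$, $\|\cdot\|_q$ is the $L^q$ norm, and $\|\cdot\|=\|\cdot\|_2$. We set $\|f\|_{\Sigma^r}=\|\J x^rf\|+\|\J p^rf\|$ and $\Sigma=\Sigma^{1.9}$. We fix $\chi\in C_0^\infty(\{|\xi|<2\})$ equal to $1$ for $|\xi|\le1$. Solutions are understood in the sense of distributions.

\subsection{Main result 1}
\begin{theorem}\label{thm1}
Let $s\ge0$ and $u_0\in H^s(\R^2)$. Then \eqref{SP} has a global solution $u\in C(\R;H^s)\cap L^4_{\rm loc}(\R;L^4)$, and its mass is conserved. On any bounded interval $I\ni0$, it is the only solution in $L^\infty(I;L^2)$ satisfying
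\begin{equation}\label{def}
\int_I\int_{|y|<1}\big|\log|y|\big|\,|u|^2\,dy\,dt<\infty .
\end{equation}
The map $u_0\mapsto u$ is continuous from $H^s$ to $C(I;H^s)$, and
\[
\sup_{t\in I}\|u(t)\|_{H^s}\le C(s,I,\lambda,\|u_0\|)\,\|u_0\|_{H^s}.
\]
\end{theorem}
\begin{remark}
Condition \eqref{def} only says that $P$ is a locally integrable function. It is automatic in $L^\infty(I;H^s)$ when $s>0$.
\end{remark}

\subsection{Main result 2}
The scaling of \eqref{SP} preserves the $\dot H^{-1}$ norm, so one may ask whether Theorem \ref{thm1} extends to some negative $s$. It does not. Let $\mathcal Z=\{u:\J x^{-1/2}u\in L^2\cap L^3\}$. By H\"older's inequality, the map $u\mapsto Pu$ is continuous from $L^3((0,T);\mathcal Z)$ to $L^1((0,T);L^1_{\rm loc})$.

\begin{theorem}\label{thm2}
Let $s<0$ and $T>0$. For every $u_0$ in a dense subset of $H^s(\R^2)$, \eqref{SP} has two solutions
\[
u^0,u^1\in C([0,T];H^s)\cap L^3((0,T);\mathcal Z)
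\]
with the following properties.
\begin{enumerate}
\item Each is a limit in $C([0,T];H^s)$ of solutions with Schwartz data.
\item There are times $t_k\downarrow0$ such that $u^1(t_k)\ne e^{i\theta}u^0(t_k)$ for all $\theta\in\R$.
\end{enumerate}
\end{theorem}
\begin{remark}
Thus \eqref{SP} is well-posed in $H^s$ if and only if $s\ge0$. For $s<0$, the solution map has no continuous extension to any ball of $H^s$, even as a map into distributions modulo time-dependent phases.
\end{remark}
\begin{remark}
The data in Theorem \ref{thm2} are sums of waves with rapidly increasing velocities. Each wave amplifies a tiny perturbation and hands it to the next slower wave while flying through it. A perturbation of an arbitrarily fast wave is thereby felt by the slowest one. This differs from the mechanisms behind ill-posedness \cite{CCT} and non-uniqueness of generalized periodic solutions \cite{Ch,Pe} for power nonlinearities. It is closer in spirit to Lorenz's error cascade \cite{Lo} and to chains of plasma echoes \cite{Be}.
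\end{remark}
\begin{remark}
We borrow several ideas. Comparing densities in a weak norm goes back to Dobrushin \cite{Do}; see \cite{GP} for a quantum version. The splitting into a complex amplitude and a real phase is that of \cite{Gr1,Ma1}, used here in lens coordinates much as in long-range scattering \cite{GV}. The passage from linear to nonlinear growth follows the principle of \cite{Gr2}. We do not discuss the WKB theorem of \cite{Ma1}.
\end{remark}

Section \ref{s2} treats the linear equation with a given density, and Theorem \ref{thm1} is proved in Section \ref{s3}. In Section \ref{s4} we construct one amplifying wave. In Section \ref{s5} we chain such waves together and prove Theorem \ref{thm2}. Appendix \ref{sA} contains elementary estimates on the Poisson term.

\section{Preliminary results}\label{s2}
For $\rho\in L^1$ put
\[
Q\rho(x)=-\frac1{2\pi}\int\Big(\log\frac{|x-y|}{\J y}\Big)\rho(y)\,dy .
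\]
The operator $Q$ commutes with translations and dilations up to additive constants, and in the equation these only produce phase factors. Let $\kappa=\log(|x|/\J x)$, which lies in $L^q$ for $1<q<\infty$. Then $Q\rho+\frac1{2\pi}\kappa*\rho$ is smooth, is bounded by $\|\rho\|_1\log(1+|x|)$, and has derivatives of each positive order bounded by $C\|\rho\|_1$.

We use the following result of Fujiwara \cite{F1,F2}; see also \cite[Section 2]{Ca}. Let $V(t,x)$ be real, measurable, locally bounded and smooth in $x$, with $\partial_x^\alpha V$ bounded for each $|\alpha|\ge2$. Then $i\partial_t+\frac12\Delta-V$ has a unitary propagator that preserves $\mathcal S$. Its $L^1\to L^\infty$ norm is at most $C|t-t'|^{-1}$ for $|t-t'|\le\delta$, where $C$ and $\delta$ depend only on the above bounds. Strichartz estimates on such intervals follow from \cite{KT}.

On a compact interval $I$, let $S=C(I;L^2)\cap L^{100/49}(I;L^{100})$, and let $S'=L^1L^2+L^{100/51}L^{100/99}$ be the corresponding space of sources. By interpolation and H\"older's inequality, multiplication by a function in $L^\infty(I;L^q)$ with $50/49\le q\le\infty$ maps $S$ to $S'$. For $z=(z_1,z_2)\in\R^4$ let
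\[
G_z(t)=e^{i(z_1\cdot(x-tp)-z_2\cdot p)} .
\]

\begin{lemma}\label{lin}
Let $M\ge2$ and $I\subset[-M,M]$, and let $\rho$ be real with $\|\rho\|_{L^\infty(I;L^1)}\le M$. Then $i\partial_t+\frac12\Delta-\lambda Q\rho$ has a unitary propagator $\U=\U_\rho(t,t')$. The following hold with constants at most $C_\lambda M^C$, where $C$ is absolute.
\begin{enumerate}
\item Every solution $u\in L^\infty(I;L^2)$ of $i\partial_tu+\frac12\Delta u=\lambda(Q\rho)u+F$ with $F\in S'$ is given by Duhamel's formula, and $\|u\|_S\lesssim\|u(t')\|+\|F\|_{S'}$.
\item $\|G_z(t)\U-\U G_z(t')\|_{L^2\to L^2}\lesssim|z|$.
\item $\U$ is bounded on $\Sigma^r$ for $1\le r\le1.9$.
\end{enumerate}
\end{lemma}
\begin{proof}
Scaling reduces (1) to densities of norm at most $1$ on an interval of length at most $2M^2$. Apply Fujiwara's result to the smooth part of the potential. For that part, uniqueness in $L^\infty L^2$ follows by duality. The remaining part satisfies
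\[
\|(\kappa*\rho)u\|_{L^{4/3}(I';L^{4/3})}\le C|I'|^{3/4}\|u\|_{L^\infty L^2}.
\]
So it is a small perturbation on intervals $I'$ whose length depends only on $\lambda$. The resulting propagator is unitary because the potential is real. Summing over the intervals gives (1).

Let $V=\lambda Q\rho$. The operator $\U_z=G_z(t)\U G_z(t')^{-1}$ is the propagator for the potential $V_z=V(t,x-tz_1-z_2)$. Since $|x|^{-1}\in L^\infty+L^{3/2}$, we have $\|V_z-V\|_{L^\infty+L^{3/2}}\lesssim|z|$. Hence (1) gives $\|(\U_z-\U)f\|_S\lesssim|z|\|f\|$, which proves (2).

By homogeneity, the second difference of $\log|x|$ with step $h$ has $L^{50/49}$ norm $c|h|^{1.96}$. The function $(\U_z+\U_{-z}-2\U)f$ solves the equation with source
\[
(V_z+V_{-z}-2V)\U f+\sum_\pm(V_{\pm z}-V)(\U_{\pm z}-\U)f .
\]
Therefore $\|\U_z+\U_{-z}-2\U\|\lesssim|z|^{1.96}$ for $|z|\le1$. Writing $\Delta_z=G_z+G_{-z}-2$, we have
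\[
\Delta_z(t)\U f=\U\Delta_z(t')f+\sum_\pm(\U_{\pm z}-\U)(G_{\pm z}(t')-1)f+(\U_z+\U_{-z}-2\U)f,
\]
so that $\|\Delta_z(t)\U f\|\lesssim\|\Delta_z(t')f\|+|z|^{1.96}\|f\|_{\Sigma^1}$. For a self-adjoint $A$ and $0<r<2$,
\[
\|\J A^rf\|^2\sim\|f\|^2+\int_0^1\|(1-\cos hA)f\|^2h^{-1-2r}dh .
\]
Taking for $A$ the components of $x-tp$ and of $p$ gives (3).
\end{proof}

The next lemma is the key to Theorem \ref{thm1}. Let $\|\sigma\|_*=\sup_\xi\J\xi^{-1/4}|\hat\sigma(\xi)|$. Until the end of Section \ref{s3}, constants may depend on $M$ and $\lambda$.

\begin{lemma}\label{dens}
Let $\rho_1,\rho_2$ be as in Lemma \ref{lin} with $0\in I$, and let $u_j=\U_{\rho_j}(t,0)f$. Then
\[
\big\||u_1(t)|^2-|u_2(t)|^2\big\|_*^2\le C\|f\|^4\Big|\int_0^t\|\rho_1-\rho_2\|_*^2\,dt'\Big| .
\]
\end{lemma}
\begin{proof}
By density we may take $f\in\Sigma^1$, so that $u_2\in L^\infty\Sigma^1$. Put $\sigma=\rho_2-\rho_1$, $W=\lambda Q\sigma$ and $B(t')=\U_{\rho_1}(t',t)e^{-i\xi\cdot x}\U_{\rho_1}(t,t')$. By \eqref{A1}, $Wu_2\in L^\infty L^2$. Differentiating $\J{B(t')u_2(t'),u_2(t')}$ therefore gives
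\[
\widehat{|u_2|^2}(t,\xi)-\widehat{|u_1|^2}(t,\xi)=i\int_0^t\J{[W,B]u_2,u_2}\,dt' .
\]
Up to an additive constant,
\[
W=\frac\lambda{4\pi^2}\int_{|\eta|\le1}(e^{i\eta\cdot x}-1)\frac{\hat\sigma(\eta)}{|\eta|^2}d\eta+W^\sharp,
\]
where $\|W^\sharp\|_4\le C\|\sigma\|_*$ by the Hausdorff--Young inequality. The contribution of $W^\sharp$ is at most $C\|f\|\int\|\sigma\|_*\|u_2\|_4\,dt'$, which is acceptable by Lemma \ref{lin}(1).

Lemma \ref{lin}(2) with $z=(\eta,-t'\eta)$ shows that
\[
\U_{\rho_1}(t,t')e^{i\eta\cdot x}\U_{\rho_1}(t',t)=e^{i\eta\cdot(x-(t-t')p)}+O(|\eta|)
\]
in operator norm. The exponential on the right commutes with $e^{-i\xi\cdot x}$ up to the factor $e^{\pm i(t-t')\xi\cdot\eta}$. Hence $\|[e^{i\eta\cdot x},B]\|\le C\min(1,|\eta|\J\xi)$. The integral of this against $|\eta|^{-2}$ over $|\eta|\le1$ is at most $C\J\xi^{1/4}$.
\end{proof}

\begin{lemma}\label{cpt}
Let $f_n\to f$ in $L^2$, and let the $\rho_n$ satisfy the hypothesis of Lemma \ref{lin} with the same $M$. Then $\{\U_{\rho_n}(t,0)f_n\}_n$ is precompact in $L^2$ for each $t$. If moreover $\rho_n\to\rho$ in $L^1(I;L^1)$, then $\U_{\rho_n}(\cdot,0)f_n\to\U_\rho(\cdot,0)f$ in $S$.
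\end{lemma}
\begin{proof}
By Lemma \ref{lin}(1) and density, we may assume $f_n=f\in\Sigma^1$. The first claim then follows from Lemma \ref{lin}(3), because $\Sigma^1$ embeds compactly in $L^2$. The second follows from Duhamel's formula and \eqref{A1}.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{s3}
We have $P=Q|u|^2-c(t)$ with $c=-\frac1{2\pi}\int\kappa|u|^2$. Multiplication by $\exp(-i\lambda\int_0^tc)$ therefore transforms \eqref{SP} into
\begin{equation}\label{SQ}
i\partial_tu+\tfrac12\Delta u=\lambda(Q|u|^2)u,\qquad u(0)=u_0 .
\end{equation}
Under \eqref{def} the function $c$ is integrable, and it depends continuously on $u\in L^4L^4$. So it suffices to treat \eqref{SQ} on a compact interval $I\ni0$.

\subsection{Existence}
Let $\rho_0=|u_0|^2$ and $\rho_{n+1}=|\U_{\rho_n}(t,0)u_0|^2$. All these densities have mass $\|u_0\|^2$. Iterating Lemma \ref{dens} gives $\|\rho_{n+1}(t)-\rho_n(t)\|_*^2\le C^{n+1}/n!$ on $I$. By Lemma \ref{cpt}, $\{\rho_n(t)\}$ is precompact in $L^1$, so it converges in $L^1$ to some $\rho(t)$. By dominated convergence and Lemma \ref{cpt}, $\rho=|\U_\rho(t,0)u_0|^2$. Hence $u=\U_\rho(t,0)u_0\in S$ solves \eqref{SQ} and conserves the mass.

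\subsection{Uniqueness}
By Lemma \ref{lin}(1), any solution in $L^\infty(I;L^2)$ equals $\U_{|u|^2}(t,0)u_0$. By Lemma \ref{dens} and Gronwall's lemma, two such solutions have the same density. They therefore coincide.

\subsection{Continuity and regularity}
Let $u_{0,n}\to u_0$ in $L^2$. Lemma \ref{dens}, unitarity and Gronwall's lemma give $\||u_n(t)|^2-|u(t)|^2\|_*\le C\|u_{0,n}-u_0\|$. By compactness the densities converge in $L^1$ for each $t$. Lemma \ref{cpt} then shows that $u_n\to u$ in $S$. This settles the case $s=0$.

For $s>0$, let $\Pi_R=1-\chi(p/R)$ and $e(R)=\|\Pi_Ru\|_S$. Split $V=\lambda Q|u|^2$ into $V^\sharp=\Pi_{R/8}V$ and $V^\flat=V-V^\sharp$. Since $|\chi(32p/R)u|^2$ has Fourier support in $|\xi|\le R/8$,
\[
\|V^\sharp\|\le CR^{-1}\big\||u|^2-|\chi(32p/R)u|^2\big\|_1\le CR^{-1}e(R/32).
\]
Fourier supports also show that $[\Pi_R,V^\flat]u=[\Pi_R,V^\flat]\Pi_{R/32}u$. Write $\chi(p/R)$ as a convolution and use $\|V^\flat(\cdot-h)-V^\flat\|_{L^\infty+L^{3/2}}\le C|h|$. This bounds the $S'$ norm of the last commutator by $CR^{-1}e(R/32)$. Lemma \ref{lin}(1), applied to $\Pi_Ru$, now gives
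\[
e(R)\le C\|\Pi_Ru_0\|+CR^{-1}e(R/32).
\]
Put $E_n=32^{ns}e(32^n)$ and $F_n=32^{ns}\|\Pi_{32^n}u_0\|$. Then $E_n\le CF_n+\frac12E_{n-1}$ for large $n$, and so
\[
E_n\le C\sum_{0\le l\le n}2^{l-n}F_l+C2^{-n}\|u_0\| .
\]
Since $\|F\|_{\ell^2}\le C\|u_0\|_{H^s}$, we obtain the $H^s$ bound. Moreover, $\|\Pi_Ru\|_{L^\infty H^s}\to0$ as $R\to\infty$, uniformly for $u_0$ in a compact subset of $H^s$. Together with the case $s=0$, this gives continuity in $H^s$, both in time and in the data. \qed

\section{An amplifying wave}\label{s4}
Fix an integer $K\ge2$ and let $v$ be large, depending on $K$ and $\lambda$. From now on, \emph{a constant $C$ in an exponent of $v$ is absolute}. In particular it does not depend on $K$. Let $0<\tau<\tau^*\le1$ with $\tau^*-\tau\ge(\log v)^{-2}$, and put
\[
s_j=\tau+\frac{j(\tau^*-\tau)}{K+1},\qquad g(t)=\prod_{j=1}^K\big(1+v^2(t-s_j)_+\big)\le2v^{2K}.
\]
Given $U\in C^1([0,\tau^*];\mathcal S)$, let $\mathcal P=i\partial_t+\frac12\Delta-\lambda Q|U|^2$. Let $L(t,t')$ be the real-linear propagator on $L^2$ of the linearized equation
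\begin{equation}\label{LE}
\mathcal Pr=\lambda Q[2\Re\bar Ur]\,U .
\end{equation}
It exists because the right side is bounded on $L^2$. For a real function $\Theta=\Theta(x_2)$ with $\Theta(0)=\Theta'(0)=0$, put
\[
\mathcal A\Theta(x_2)=\int2\Re\Big(\overline{U(\tau^*)}\,L(\tau^*,\tau)\big(i\Theta U(\tau)\big)\Big)dx_1 .
\]
For $f$ on $\R$, let $[f]_v=\|\J y^{-2}f(vy)\|_{L^2(\R)}$.

\begin{proposition}\label{amp}
There is a function $U$ with the following properties.
\begin{enumerate}
\item $\|U\|_{\Sigma^6}+\|\partial_tU\|_{\Sigma^4}\le v^C$ and $\|\mathcal PU\|\le v^{-10K}$.
\item $\|L(t,t')\|\le v^2g(t)/g(t')$ for $t'\le t$. Also $\|L(t,t')\|\le v^2$ for $t,t'\le(s_0+s_1)/2$, in either order.
\item $\|(\mathcal A\Theta)(v\,\cdot)\|\le v^{2K+1}[\Theta'']_v$.
\item There are $\alpha\in C^1(\R)$ and $d\in[-v^2,v^2]$ such that
\[
\|(\mathcal A(x_2^2/2)-\alpha)(v\,\cdot)\|\le1,\qquad|\alpha|+v|\alpha'|\le v^{2K+1},\qquad|\alpha(d)|\ge v^{2K+0.99}.
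\]
\end{enumerate}
\end{proposition}
The function $U$ is a row of $K$ Gaussian beams, the $j$th of which focuses at time $s_j$. At its focus a beam turns a phase perturbation into a density perturbation. The field of the latter then imprints a much larger phase on the next beam.

\subsection{Construction of $U$}
We write $X\la Y$ if $X\le c(\log v)^cY$ with $c$ independent of $v,\tau,\tau^*$. Set
\begin{gather*}
\eps=v^{-1/(300K)},\qquad D=\eps^{-1/(10K)},\qquad m=\eps v^2,\qquad Z_j=jDve_1,\\
\ell_j=v^{-1}\J{v^2(t-s_j)},\qquad\vartheta_j=\tfrac\pi2+\arctan v^2(t-s_j).
\end{gather*}
We shall often use the relations
\[
\ell_j\le2v,\quad\dot\vartheta_j=\ell_j^{-2},\quad\sin\vartheta_j=\frac1{v\ell_j},\quad\int_0^1\frac v{\ell_j}dt\la1,\quad m|t-s_j|\le\eps v\ell_j,
\]
and also $v\la\ell_j$ when $|t-s_j|\ge(s_1-s_0)/2$.

Let $H=\frac12(|y|^2-\Delta)-1$ and $\gamma=\pi^{-1/2}e^{-|y|^2/2}$, so that $H\gamma=0$. The lens transform
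\[
\mathcal L_jw(x)=\ell_j^{-1}e^{-i\vartheta_j+i\dot\ell_j\ell_j|y|^2/2}w(y),\qquad y=(x-Z_j)/\ell_j,
\]
satisfies $(i\partial_t+\frac12\Delta)\mathcal L_j=\mathcal L_j(i\partial_t-\ell_j^{-2}H)$.

Identify $\R^2$ with $\mathbb C$ and let $\mathcal K(\zeta)=-\frac1{2\pi}\chi(4\zeta)\log|1+\zeta|$. For $\rho=(\rho_1,\dots,\rho_K)$ define
\[
\V_j[\rho]=\lambda m\Big(Q\rho_j(y)+\sum_{i\ne j}\int\mathcal K\Big(\frac{\ell_jy-\ell_iy'}{(j-i)Dv}\Big)\rho_i(y')\,dy'\Big)+\text{const}.
\]
The constant is chosen so that, without the cutoff $\chi$, this would be the value at $Z_j+\ell_jy$ of $\lambda Q[\sum_im\ell_i^{-2}\rho_i((\cdot-Z_i)/\ell_i)]$. It is linear in $\rho$ and is $\la m\sum_i\|\J y\rho_i\|_1$. The cutoff acts only where $|y|+|y'|\ge D/8$.

With $\T_\phi a=\nabla\phi\cdot\nabla a+\frac12a\Delta\phi$, consider the system
\begin{equation}\label{M}
\begin{aligned}
\partial_ta_j&=-\ell_j^{-2}(iH+\T_{\phi_j})a_j,&a_j(s_j)&=\gamma,\\
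\partial_t\phi_j&=-\tfrac12\ell_j^{-2}|\nabla\phi_j|^2-\V_j[(|a_i|^2)_i],\qquad&\phi_j(s_j)&=0.
\end{aligned}
\end{equation}
For an amplitude $a$, the notation $a=O(X)$ means that $\|a\|_{\Sigma^r}\la X$ for every $r$.

Start from $a_j=\gamma$ and $\phi_j=0$ and iterate. At each step, first update $\phi_j$ by integrating the second equation. Then update $a_j$ by Duhamel's formula for $e^{-i\vartheta_jH}$, using the new $\phi_j$ and the old $a_j$ in $\T_{\phi_j}a_j$. We have $\int\ell_j^{-2}\,v\ell_j\,dt\la1$ and $m|t-s_j|\le\eps v\ell_j$. By induction, the $n$th step therefore changes $a_j$ by $O(\eps^n)$, and changes $\nabla\phi_j$ by $\la\eps^nv\ell_j$ in every $W^{r,\infty}$. After finitely many steps we obtain
\begin{equation}\label{base}
a_j=\gamma+O(\eps),\qquad\|\nabla\phi_j\|_{W^{r,\infty}}\la\eps v\ell_j\quad\text{for every }r,
\end{equation}
and \eqref{M} holds up to \emph{negligible} errors. By this we mean errors of size $v^{-A}$, where $A$ may be fixed as large as we wish in terms of $K$.

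Put $U_j=\sqrt m\,\mathcal L_j(a_je^{i\phi_j})$ and $U=\sum_jU_j$. The amplitudes decay rapidly and $D$ is a positive power of $v$. Hence the products $U_i\bar U_j$ with $i\ne j$ are negligible, and so is the effect of the cutoff. It follows that $\J y^n\mathcal PU_j$ is negligible in $L^2$ for every fixed $n$. This proves (1).

\subsection{Upper bounds}
Fix $n_0$ large, depending on $K$, and let $\|\psi\|_{(r)}=\|\J y^{-n_0}\psi\|_{H^{r+2}}$. For a phase $\psi$, the notation $\psi=O(X)$ means that $\|\psi\|_{(r)}\la X$ for every $r$. By \eqref{base}, $\int\ell_j^{-2}\|\nabla\phi_j\|_{W^{r,\infty}}dt\la\eps$. Standard energy estimates then show that the propagator of $\partial_t+\ell_j^{-2}\nabla\phi_j\cdot\nabla$ is uniformly bounded in each norm $\|\cdot\|_{(r)}$. Likewise, the propagator of $\partial_t+\ell_j^{-2}(iH+\T_{\phi_j})$ is uniformly bounded on each $\Sigma^r$.

\begin{lemma}\label{ode}
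Suppose that bounded nonnegative functions $\mathsf a,\mathsf f$ satisfy, for $t\ge t'$,
\[
\mathsf a(t)\la\mathsf a_0+\int_{t'}^t\sum_j\ell_j^{-2}\,\mathsf f,\qquad\mathsf f(t)\la\mathsf f_0+m\int_{t'}^t\mathsf a .
\]
Then $\mathsf f(t)\la(\mathsf f_0+m\mathsf a_0)g(t)/g(t')$. Backward in time on $[0,(s_0+s_1)/2]$, the same holds with $g=1$.
\end{lemma}
\begin{proof}
We have $\mathsf f(t)\la\mathsf f_0+m\mathsf a_0+\sum_j\int_{t'}^tm(t-t'')(\ell_j^{-2}\mathsf f)(t'')\,dt''$. Looking at the $j$th factor of $g$, we see that
\[
v^2(t-t'')g(t'')\le g(t)(1+v^2|t''-s_j|)\le2g(t)\,v\ell_j(t'').
\]
So the integral operator has norm $\la\eps\sum_j\int v/\ell_j\la\eps$ for the norm $\sup\mathsf f/g$. On $[0,(s_0+s_1)/2]$ we simply have $m\ell_j^{-2}\la\eps$.
\end{proof}

Let $r$ solve \eqref{LE} and put $W=\lambda Q[2\Re\bar Ur]$. Let the real functions $\psi_j$ solve
\[
(\partial_t+\ell_j^{-2}\nabla\phi_j\cdot\nabla)\psi_j=-W(t,Z_j+\ell_jy),
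\]
with initial values to be chosen. Then $r'=r-\sum_ji\psi_jU_j$ satisfies
\[
\mathcal Pr'=-i\sum_j\Big(\psi_j\mathcal PU_j+\sqrt m\,\ell_j^{-2}\mathcal L_j(e^{i\phi_j}\T_{\psi_j}a_j)\Big).
\]
Hence $\mathsf a=m^{-1/2}\|r'\|$ and $\mathsf f=\sum_j\|\psi_j\|_{(0)}$ satisfy the first inequality of Lemma \ref{ode}.

For the second inequality, note that $2\Re\bar Ur=\sum_i2\Re\bar U_ir'$ up to a negligible multiple of $\mathsf f$, in $L^1\cap L^2$ with weights. We estimate the potential of each term in the norm $\|\cdot\|_{(0)}$ of the $j$th frame.
\begin{itemize}
\item For $i=j$ it is $\la m\mathsf a$, by scaling and the $L^2$ boundedness of $\nabla^2Q$.
\item For $i\ne j$, the part of the density outside $|x-Z_i|\le Dv/4$ is a negligible multiple of $\mathsf a$. On $|x-Z_j|\le Dv/2$, the potential of the remaining part and its $y$-derivatives are $\la m\mathsf a$. Elsewhere $|y|\ge D/4$, and the weight $\J y^{-n_0}$ compensates for the loss of a factor $v^C$.
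\end{itemize}
The negligible multiple of $\mathsf f$ is absorbed by Gronwall's lemma. So Lemma \ref{ode} applies.

Taking $\psi_j(t')=0$ gives $\|L(t,t')\|\la mg(t)/g(t')$, and similarly backward in time. This proves (2).

For (3) take $\psi_j(\tau)=\Theta(\ell_j(\tau)y_2)$. Then $\mathsf a(\tau)=0$ and $\mathsf f(\tau)\la v^2[\Theta'']_v$. Since $\int\ell_j^{-2}g\,dt\la v^{2K-2}$, we get $\mathsf a(\tau^*)\la v^{2K}[\Theta'']_v$. The Cauchy--Schwarz inequality in $x_1$ gives
\[
\|(\mathcal A\Theta)(v\,\cdot)\|\la mv^{-1}\cdot v^{2K}[\Theta'']_v=\eps v^{2K+1}[\Theta'']_v,
\]
which proves (3).

\subsection{The linearized system}
To prove (4), we solve the linearization of \eqref{M}:
\begin{equation}\label{ML}
\begin{aligned}
&\partial_tb_j=-\ell_j^{-2}\big((iH+\T_{\phi_j})b_j+\T_{\psi_j}a_j\big),&&b_j(\tau)=0,\\
&\partial_t\psi_j=-\ell_j^{-2}\nabla\phi_j\cdot\nabla\psi_j-\V_j[\sigma],&&\psi_j(\tau)=\tfrac12\ell_j(\tau)^2y_2^2,
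\end{aligned}
\end{equation}
where $\sigma_i=2\Re\bar a_ib_i$. We have $\|\T_\psi a_j\|_{\Sigma^r}\la\|\psi\|_{(r)}$ and $\|\V_j[\sigma]\|_{(r)}\la m\sum_i\|b_i\|_{\Sigma^r}$. So \eqref{ML} has a smooth solution, and Lemma \ref{ode} applies to it for every $r$.

The function $\sum_j\sqrt m\,\mathcal L_j((b_j+i\psi_ja_j)e^{i\phi_j})$ solves \eqref{LE} up to a negligible error. By (2), it differs negligibly from $L(t,\tau)(\frac i2x_2^2U(\tau))$. The first claim in (4) therefore holds with
\begin{equation}\label{alpha}
\alpha(x_2)=\sum_j\frac m{\ell_j}\int\sigma_j\Big(y_1,\frac{x_2}{\ell_j}\Big)dy_1\Big|_{t=\tau^*}.
\end{equation}
Put
\[
Y_j=v^2(m\eps)^{j-1},\qquad\Psi_j=\psi_j(s_j),\qquad b_j^0=e^{-i\vartheta_jH}(i\Psi_j\gamma)-i\Psi_j\gamma .
\]

\begin{lemma}\label{size}
Let $1\le j\le K$.
\begin{enumerate}
\item[(a)] On $[\tau,s_j]$, all $\psi_i$ are $O(Y_j)$, $\psi_j=\Psi_j+O(Y_j(\eps+s_j-t))$, and $b_i=O(\eps^2Y_j)$ for $i\ne j$.
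\item[(b)] On $[\tau,s_{j+1}]$, $b_j=b_j^0+O(\eps Y_j)$ and $\Re\gamma b_j^0=O(Y_j/(v\ell_j))$.
\item[(c)] On $[s_j,s_{j+1}]$, $\psi_i=\psi_i(s_j)+O(\eps Y_j+Y_{j+1}(t-s_j))$ for all $i$, and $b_i=O(\eps^2Y_jv/\ell_i)$ for $i\ne j$.
\end{enumerate}
\end{lemma}
\begin{proof}
On $[\tau,s_1]$, Lemma \ref{ode} gives $\psi_i=O(Y_1)$. Then \eqref{ML} gives $b_i=O(Y_1/(v\ell_i))$ and $\psi_1=\psi_1(\tau)+O(\eps Y_1)$. So (a) holds for $j=1$.

Assume (a) for $j$, and write $Y=Y_j$ and $Y'=Y_{j+1}=\eps^2v^2Y$. The function $\Re\gamma b_j^0$ vanishes for $\vartheta_j=0$ and $\vartheta_j=\pi$, because $e^{-i\pi H}$ is the reflection $y\mapsto-y$. This gives the second claim in (b). Next, $\partial_tb_j^0=-\ell_j^{-2}(iHb_j^0+\T_{\Psi_j}\gamma)$. So $b_j-b_j^0$ solves the equation for $b_j$ with the source replaced by
\begin{equation}\label{src}
-\ell_j^{-2}\big(\T_{\phi_j}b_j^0+\T_{\Psi_j}(a_j-\gamma)+\T_{\psi_j-\Psi_j}a_j\big),
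\end{equation}
and its value at $\tau$ is $O(Yv^{-2})$. The first two terms of \eqref{src} integrate to $O(\eps Y)$ by \eqref{base}. On $[\tau,s_j]$ the third does too, by (a). This proves (b) up to time $s_j$.

Now fix $r$ and let
\[
\mathcal N=\frac1{\eps Y}\sup_{[s_j,s_{j+1}]}\Big(\|b_j-b_j^0\|_{\Sigma^r}+\sum_{i\ne j}\frac{\ell_i}v\|b_i\|_{\Sigma^r}\Big).
\]
On this interval, $\|\sigma_j\|_{\Sigma^r}\la Y/(v\ell_j)+(1+\mathcal N)\eps Y$. For $i\ne j$ we have $\int_{s_j}^tv/\ell_i\la t-s_j$ and $\int_{s_j}^t\ell_i^{-2}\la1/(v\ell_i(t))$. The phase equation gives, for all $i$,
\[
\|\psi_i(t)-\psi_i(s_j)\|_{(r)}\la\eps Y+(1+\mathcal N)Y'(t-s_j).
\]
Inserting this into \eqref{src} and \eqref{ML}, we obtain
\[
\|b_j-b_j^0\|_{\Sigma^r}\la\eps Y+\mathcal N\eps^2Y,\qquad\|b_i\|_{\Sigma^r}\la(1+\mathcal N)\eps^2Yv/\ell_i\quad(i\ne j).
\]
Thus $\mathcal N\la1+\eps\mathcal N$, and (b) and (c) follow.

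Finally, $Y\le\eps^2Y'$, so the first and third claims in (a) hold for $j+1$. The second is trivial for $t\le s_j$. For $t\ge s_j$, integrate the equation for $\psi_{j+1}$ from $t$ to $s_{j+1}$. The transport term and the $\sigma_i$ with $i\ne j$ contribute $O(\eps Y')$, and $\sigma_j$ contributes $O(\eps Y+Y'(s_{j+1}-t))$.
\end{proof}

\subsection{The effect of a focus}
Let $\mathcal E(u)=-\frac1{4\pi}\iint\log|x-x'|\,|u(x)|^2|u(x')|^2dx\,dx'$. For smooth real $\Psi,\varphi$ whose derivatives grow polynomially, define
\[
\C(\Psi,\varphi)=\int_\R\partial_\mu\partial_\nu\,\mathcal E\big(e^{it\Delta/2}e^{i\mu\Psi(-p)+i\nu\varphi(p)}\gamma\big)\Big|_{\mu=\nu=0}dt,
\]
and extend this bilinear form to complex $\varphi$ by linearity.

In lens variables the argument of $\mathcal E$ is $e^{-i\vartheta H}(e^{i\mu\Psi(y)+i\nu\varphi(-y)}\gamma)$, with $\cot\vartheta=-t$. At $\vartheta=0$ and $\vartheta=\pi$ its density is $\gamma^2$, and the $\vartheta$-derivative of the density is linear in $(\mu,\nu)$. The integrand is therefore $O(\J t^{-2})$, and $|\C(\Psi,\varphi)|\lesssim\|\Psi\|_{(r)}\|\varphi\|_{(r)}$ for some $r$.

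By translation invariance, $\C$ vanishes when either argument is affine. By reflection symmetry, $\C(y_k^2,y_1y_2)=0$. Also,
\[
\mathcal E\big(e^{-i(t_1p_1^2+t_2p_2^2)/2}\gamma\big)=-\frac1{4\pi}\log(\J{t_1}+\J{t_2})+\text{const},
\]
because the mean of $\log|a\cos\theta+ib\sin\theta|$ over the circle is $\log\frac{a+b}2$. Differentiating twice, and using $\int\J t^{-4}dt=\int t^2\J t^{-4}dt=\pi/2$, we find
\begin{equation}\label{nondeg}
\C(y_k^2,y_k^2)=-\tfrac18,\qquad\C(y_1^2,y_2^2)=\C(y_2^2,y_1^2)=\tfrac18 .
\end{equation}

\begin{lemma}\label{focus}
For $s_j+\eps\le t\le s_{j+1}$ and $\eta\in\R^2$,
\[
\int e^{i\eta\cdot y}\sigma_j\,dy=\lambda\eps\,\C(\Psi_j,e^{i\eta\cdot y})+O(\eps^2Y_j),
\]
where the implicit constant grows polynomially in $\eta$.
\end{lemma}
\begin{proof}
We drop the index $j$ and write $f^\pm(y)=f(y\pm\eta/(2v\ell))$. For $u=\mathcal L(ae^{i\phi})$,
\[
F:=\J{e^{i\eta\cdot p/v}u,u}=\int\W\,dy,\qquad\W=e^{i\dot\ell\eta\cdot y/v}e^{i(\phi^+-\phi^-)}a^+\bar a^- .
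\]
Heisenberg's equation reads $\partial_tF=-i\int(\V^+-\V^-)\W\,dy$, up to a negligible error. Let $\delta$ denote the variation in the direction $(b,\psi)$, so that $\delta\V=\V_j[\sigma]$. Then, again up to a negligible error,
\begin{equation}\label{dF}
\partial_t\delta F=-i\int\big((\V^+-\V^-)\delta\W+(\delta\V^+-\delta\V^-)\W\big)dy .
\end{equation}
Let the subscript $0$ indicate that $(a,\phi,b,\psi)$ is replaced by $(\gamma,0,b^0,\Psi)$ and that the other beams are omitted. Taking the difference $f^+-f^-$ gains a factor $1/(v\ell)$. So \eqref{base} and Lemma \ref{size} give, on $[\tau,s_{j+1}]$,
\begin{gather*}
\W=\W_0+O(\eps),\qquad\delta\W=\delta\W_0+O(\eps Y),\qquad\delta\W_0=O(Y/(v\ell)),\\
\V_0^+-\V_0^-=O(\eps v/\ell),\qquad\delta\V_0^+-\delta\V_0^-=O(\eps Y/\ell^2),\\
(\V-\V_0)^+-(\V-\V_0)^-=O(\eps^2v/\ell+\eps),\\
(\delta\V-\delta\V_0)^+-(\delta\V-\delta\V_0)^-=O(\eps^2Yv/\ell)+O\Big(\eps\frac v\ell\sum_{i\ne j}\|b_i\|\Big).
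\end{gather*}
The lone $\eps$ in the third line comes from the other beams, whose potential has $y$-gradient $\lesssim m\ell/(Dv)$. Consequently, adding the subscript $0$ throughout the right side of \eqref{dF} changes its time integral by $O(\eps^2Y)$.

What remains is the $\mu$-derivative at $0$ of $\lambda m\J{i[Q|u_\mu|^2,e^{i\eta\cdot p/v}]u_\mu,u_\mu}$, where $u_\mu=\mathcal Le^{-i\vartheta H}(e^{i\mu\Psi}\gamma)$ is a free solution. Rescale time by $v^2$ and space by $v$, and note that
\[
\partial_\nu\mathcal E(e^{i\nu\varphi(p)}u)|_{\nu=0}=\J{i[Q|u|^2,\varphi(p)]u,u}.
\]
The remaining term is then $\lambda\eps$ times the integrand of $\C(\Psi,e^{i\eta\cdot y})$. Extending the integral to $\R$ costs $O(Yv^{-2})$, and $\delta F(\tau)=O(Yv^{-2})$.

Finally, for $t\ge s_j+\eps$ we have $1/(v\ell)\le\eps^2$, $\dot\ell/v=1+O(\eps^2)$, $\sigma_j=O(\eps Y)$, $\phi^+-\phi^-=O(\eps)$ and $\psi^+-\psi^-=O(\eps^2Y)$. Hence $\delta F(t)=\int e^{i\eta\cdot y}\sigma_j\,dy+O(\eps^2Y)$.
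\end{proof}

\subsection{The lower bound}
Let $\Pi_1=y_2^2$, and let $\Pi_j=y_1^2-y_2^2$ for $j\ge2$. We claim that
\begin{equation}\label{Psi}
\Psi_j=\text{affine}+c_jY_j\big(\Pi_j+O(D^{-1})\big),\qquad D^{-4(j-1)}\la|c_j| .
\end{equation}
For $j=1$ this follows from $\Psi_1=\psi_1(\tau)+O(\eps Y_1)$.

Integrate the equation for $\psi_{j+1}$ over $[s_j,s_{j+1}]$. As in the proof of Lemma \ref{size}, everything except the contribution of $\sigma_j$ on $[s_j+\eps,s_{j+1}]$ is $O(\eps Y_{j+1})$. Writing $\mathcal K$ as a Fourier integral and using Lemma \ref{focus}, we obtain
\[
\Psi_{j+1}(y)=\text{const}-\lambda^2m\eps\int_{s_j}^{s_{j+1}}\C\Big(\Psi_j,\mathcal K\Big(\frac{\ell_{j+1}y-\ell_j\,\cdot\,}{Dv}\Big)\Big)dt+O(\eps Y_{j+1}).
\]
Expand $\mathcal K$ to fourth order at the origin. The remainder is $O(D^{-5})$ as a function of $(y,y')$. Terms of degree at most one in $y'$ are annihilated by $\C$, and terms of degree at most one in $y$ are affine. Only one term is left:
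\[
\frac3{4\pi}\frac{\ell_j^2\ell_{j+1}^2}{(Dv)^4}\big((y_1^2-y_2^2)(y_1'^2-y_2'^2)-4y_1y_2y_1'y_2'\big).
\]
By \eqref{nondeg}, $\C(\Pi_j,y_1^2-y_2^2)\ne0$, while $\C(\Pi_j,y_1y_2)=0$. Since $\eps=D^{-10K}$, this proves \eqref{Psi} for $j+1$.

By \eqref{nondeg} again, $\C(\Pi_K,\cos\eta_2y_2)\ne0$ for some small fixed $\eta_2$. Lemma \ref{focus} and \eqref{Psi} then show that $\tilde\sigma(y_2)=\int\sigma_K(\tau^*,y)\,dy_1$ satisfies $\eps Y_KD^{-4K+4}\la\|\tilde\sigma\|_1$. On the other hand, $\sigma_K(\tau^*)=O(\eps Y_K)$. Hence $\eps Y_KD^{-4K+3}\la|\tilde\sigma(y_*)|$ at some point $|y_*|\le D$. The other $\sigma_i(\tau^*)$ are $O(\eps^2Y_K)$. Since $(m/v)\eps Y_K=\eps^{2K}v^{2K+1}$, formula \eqref{alpha} gives (4) with $d=\ell_K(\tau^*)y_*$. Proposition \ref{amp} is proved. \qed

\section{Proof of Theorem \ref{thm2}}\label{s5}
We may assume $-\frac12\le s<0$. Fix $f\in\mathcal S$; we construct $u_0$ arbitrarily close to $f$ in $H^s$. We choose three large numbers in turn: an absolute constant $B$; then $K$, depending on $B$ and $s$; then $k_0$, depending on $K,\lambda,f,T$.

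\subsection{The initial data}
Put
\[
v_k=\exp\big((7/4)^k\big),\qquad t_k=2^{-k},\qquad h_k=v_k^{-K/100},\qquad\delta_k=v_k^{-B}.
\]
For $k\ge k_0$, apply Proposition \ref{amp} with $(v,\tau,\tau^*)=(v_k,t_{k+1},t_k-h_k)$. Denote the resulting objects by $U_k,L_k,g_k,\mathcal A_k,\alpha_k,d_k$, and let $U_k^*=U_k(t_k-h_k)$. Define $N_k>0$ and $\beta_k\in\R$ by $\beta_{k_0-1}>0$ and
\[
|\beta_k|=v_k^{-2K}\delta_k,\qquad\beta_{k-1}=\lambda\beta_k\alpha_k(d_k)/N_k .
\]
Then $N_k=v_k^{8K/7+O(B)}$. Since $K$ is much larger than $B$,
\begin{equation}\label{num}
v_k^K\le N_k\le v_k^{2K},\quad N_k^{1.74}\le N_{k+1}\le N_k^{1.76},\quad|\beta_k|\ge\frac{\delta_{k+1}}{N_{k+1}}\ge N_k^{-1.77}.
\end{equation}
The $k$th wave travels along the line $X_k(t)$, where
\[
X_{k_0-1}=0,\qquad X_k(t)=X_{k-1}(t)+N_k(t-t_k)e_1-d_ke_2 .
\]
Let $\xi_k=\dot X_k$, and let $\G_k(t)w=e^{i(\xi_k\cdot x-|\xi_k|^2t/2)}w(x-X_k(t))$ be the associated Galilean transformation. For a real density $\sigma$, let $\Theta=\Theta^k[\sigma]$ be the function of $x_2$ given by
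\[
\Theta''(x_2)=\frac\lambda{N_k}\int\sigma(x_1,x_2+d_k)\,dx_1,\qquad\Theta(0)=\Theta'(0)=0 .
\]

Fix $n>k_0$. Starting from $\Theta_n=\beta_nx_2^2/2$, define for $k=n,n-1,\dots,k_0$
\[
r_k(t)=L_k(t,t_{k+1})\big(i\Theta_kU_k(t_{k+1})\big),\quad\sigma_k=2\Re\overline{U_k^*}\,r_k(t_k-h_k),\quad\Theta_{k-1}=\Theta^k[\sigma_k].
\]

\begin{lemma}\label{casc}
For $k_0\le k\le n$ we have $\|r_k(t)\|\le v_k^C|\beta_k|g_k(t)\le v_k^C\delta_k$ and $\|\sigma_k\|_1\ge\delta_k$.
\end{lemma}
\begin{proof}
Let $\omega_k=[\Theta_k''/\beta_k-1]_{v_k}$, so that $\omega_n=0$. By construction,
\[
\Theta_k''(x_2)/\beta_k=\mathcal A_{k+1}(\Theta_{k+1}/\beta_{k+1})(x_2+d_{k+1})/\alpha_{k+1}(d_{k+1}).
\]
Since $v_{k+1}/v_k=v_k^{3/4}$, parts (3) and (4) of Proposition \ref{amp} give
\[
\omega_k\le Cv_{k+1}^{0.01}\big(v_k^{-3/4}+v_k^{3/8}\omega_{k+1}\big).
\]
By descending induction, $\omega_k\le v_k^{-2/3}$ for $k\ge k_0-1$. In particular $\|\Theta_kU_k\|\le v_k^C|\beta_k|$, and Proposition \ref{amp}(2) gives the first claim. Also $\int|\Theta_{k-1}''|\ge|\beta_{k-1}|$, so $\|\sigma_k\|_1\ge|\beta_k\alpha_k(d_k)|\ge\delta_k$.
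\end{proof}

Let $\iota\in\{0,1\}$ and $\Theta_k^0=\Theta^{k+1}[|U_{k+1}^*|^2]$. Set $f_{k_0-1}=f$ and
\[
f_k=U_k(0)-L_k(0,t_{k+1})\big(i\Theta_k^0U_k(t_{k+1})\big)\quad(k_0\le k<n),\qquad f_n=U_n(0)+\iota r_n(0).
\]
The correction in $f_k$ will cancel the unperturbed field of wave $k+1$. For $k<n$, $f_k$ depends on neither $n$ nor $\iota$.

We have $\|f_k-U_k(0)\|\le v_k^C/N_k$. We also have $\|f_k\|_\Sigma\le v_k^C$; this follows from Duhamel's formula and Lemma \ref{lin}(3), because the right side of \eqref{LE} has $\Sigma^2$ norm at most $v^C\|r\|$. Hence $\|\G_k(0)f_k\|_{H^s}\le v_k^CN_k^{-|s|}$. Since $K|s|$ is large, the data
\[
u_{0,n}^\iota=\sum_{k=k_0-1}^n\G_k(0)f_k
\]
converge in $H^s$, as $n\to\infty$, to a limit $u_0$ that does not depend on $\iota$. This limit tends to $f$ as $k_0\to\infty$. Let $u=u_n^\iota$ be the solution of \eqref{SQ} on $[0,T]$ with datum $u_{0,n}^\iota$. All bounds below are uniform in $n$ and $\iota$.

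\subsection{Decoupling}
For $k_0-1\le l\le k\le n$, put
\[
w_l=\U_{|u|^2}(t,0)\G_l(0)f_l,\qquad\rho_k=\Big|\sum_{l\le k}w_l\Big|^2,\qquad w_{l,k}=\U_{\rho_k}(t,0)\G_l(0)f_l .
\]
Thus $u=\sum_lw_l$ and $w_{l,n}=w_l$. Since $\|\rho_k\|_1\le v_k^C$, Lemma \ref{lin}(3) and Galilean invariance give
\begin{equation}\label{loc}
\|\G_l^{-1}w_{l,k}\|_\Sigma\le v_k^C .
\end{equation}
Below, $\theta$ denotes various real functions of time.

\begin{lemma}\label{peel}
We have $\|w_l-e^{i\theta}w_{l,k}\|\le N_{k+1}^{-0.9}$. If $l<k$, then
\[
\|w_{l,k}-e^{i\theta}w_{l,k-1}\|\le v_k^C/N_k,\qquad\|w_{l,k}-w_{l,k-1}\|\le C_lv_k^C/N_k .
\]
\end{lemma}
\begin{proof}
The first bound is trivial for $k=n$. Assume it for $k$, and let $l<k$. By the Cauchy--Schwarz inequality and \eqref{loc},
\[
\big\|\J{y-X_l}^{-1}(\rho_k-\rho_{k-1})\big\|_1\le v_k^C\big\|\J{y-X_l}^{-1}w_k\big\|\le v_k^C\big(\J{X_k-X_l}^{-1}+N_{k+1}^{-0.9}\big).
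\]
Since $|\xi_k-\xi_l|\ge N_k$, the time integral of this is at most $v_k^C/N_k$. Duhamel's formula and \eqref{A2}, applied in the frame of $X_l$, give the second bound. The same argument in the frame of $X_{k_0-1}=0$ gives the third. The first bound for $k-1$ follows from the second.
\end{proof}

\subsection{Transmission of the perturbation}
\begin{proposition}\label{trans}
For $k_0\le k\le n$ and $|t-t_k|\le h_k$,
\[
\big\|\J x\big(|\G_k^{-1}w_{k,k}(t)|^2-|U_k^*|^2-\iota\sigma_k\big)\big\|_1\le\delta_k^{4/3}.
\]
\end{proposition}
\begin{proof}
We use descending induction on $k$. Write $v,N,\delta,\beta,U,L,g,\tau,\tau^*$ for the objects of level $k$. Put $\eta=|\beta|\delta^{1/2}$, so that $N^{-1.78}\le\eta\le N^{-1}$, and let $J=[\tau-1/N,\tau+1/N]$. We treat the case $k<n$. For $k=n$, use $w_{n,n}$ in place of $w_{k,k+1}$, omit wave $k+1$, and take $W=0$ below.

\emph{Step 1: the equation for wave $k$.} In the frame of $X_k$, the function $w=\G_k^{-1}w_{k,k+1}$ evolves under the potential generated by $\rho_{k+1}$. We list the contributions of $\rho_{k+1}-|w_{k,k+1}|^2$ to the equation. They are measured in $L^1((0,\tau^*);L^2)$, modulo real functions of $t$ times $w$.
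\begin{itemize}
\item Replacing each $w_l$ by $e^{i\theta}w_{l,k+1}$ costs $v^CN_{k+2}^{-0.9}$, by \eqref{A1}.
\item Products of two different waves, one of which has index $k$ or $k+1$, cost $v^CN^{-1.9}$, by \eqref{A4}.
\item For $l<k$ we have $|X_k-X_l|\ge N(t_k-t)\ge N^{0.99}$. By \eqref{A3} and \eqref{loc}, the waves $l<k$ together contribute a term $E(t)\cdot x\,w$ with $\int|E|\le v^C/N$, plus an error $v^CN^{-1.83}$.
\item Outside $J$, wave $k+1$ similarly contributes such a linear term, plus an error $v^CN_{k+1}^{-1}(N/N_{k+1})^{0.85}\le N^{-2}$.
\item On $J$, the induction hypothesis lets us replace the density of wave $k+1$ by $\rho^*(x-X(t))$, where $\rho^*=|U_{k+1}^*|^2+\iota\sigma_{k+1}$ and $X=X_{k+1}-X_k$. By \eqref{A2} and \eqref{num}, the cost is at most
\[
v^C\delta_{k+1}^{4/3}\int_J\J{X(t)}^{-1}dt\le v^C\delta_{k+1}^{4/3}/N_{k+1}\le v^C|\beta|\delta^{7/12}.
\]
\end{itemize}
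The sum of these errors is at most $\eta/2$. The $L^1\cap L^2$ norm and the second moment of $\rho^*$ are at most $v^C$. So \eqref{A5} gives
\begin{equation}\label{kick}
\lambda\int_JQ[\rho^*(\cdot-X(t))]\,dt=A(x)-\Theta_k^0-\iota\Theta_k+O(N^{-2}\J x^2),
\end{equation}
where $A$ is affine, $|A(0)|\le v^C/N$ and $|\nabla A|\le v^C/N_{k+1}$. Put
\[
W=\mathbf 1_J(t)\big(\lambda Q[\rho^*(\cdot-X(t))]-\tfrac N2A\big),
\]
and include $\frac N2\mathbf 1_J\nabla A$ in $E$.

We remove the linear terms by the Avron--Herbst transformation \cite{AH}:
\[
w(t,x)=e^{i(\dot q\cdot x+\theta)}\tilde w(t,x-q),\qquad\ddot q=-E,\quad q(0)=\dot q(0)=0 .
\]
Since $|q|+|\dot q|\le v^C/N$, the resulting translation of $W$ costs $v^CN^{-2}$. Thus $\|\tilde w\|_\Sigma\le v^C$ and $\tilde w(0)=f_k$. By \eqref{A1}, as long as $r=\tilde w-U$ satisfies $\|r\|\le1$,
\begin{equation}\label{req}
\mathcal Pr-\lambda Q[2\Re\bar Ur]U=W\tilde w+F+R,\qquad\|F\|_{L^1L^2}\le\eta,\quad\|R\|\le v^C\|r\|^{1.9}.
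\end{equation}

\emph{Step 2: up to the time $\tau_+=\tau+1/N$.} We have $\|r(0)\|+\int\|W\tilde w\|\,dt\le v^C/N$. Proposition \ref{amp}(2) and a continuity argument give $\|r\|\le v^C/N$ on $[0,\tau_+]$. In particular $\|\tilde w(t)-U(\tau)\|\le v^C/N$ for $t\in J$. Using \eqref{A1}, and interpolation with the $\Sigma$ bound for the affine part of $W$, we get
\[
\|W(t)(\tilde w(t)-U(\tau))\|\le v^CN^{-0.9}.
\]
Next, $\varphi=iW(t)U(\tau)$ has $\Sigma^2$ norm at most $v^C$. So $\|L(\tau,t)\varphi-\varphi\|\le v^C/N$ for $t\in J$. Duhamel's formula for \eqref{req} now gives
\[
r(\tau_+)=L(\tau_+,\tau)\Big(-i\Theta_k^0U(\tau)-i\int_JW\,dt\;U(\tau)\Big)+O(v^C\eta)=\iota r_k(\tau_+)+O(v^C\eta),
\]
where the last equality is \eqref{kick}. For $k=n$, the same conclusion follows from $r(0)=\iota r_n(0)$.

\emph{Step 3: up to the time $\tau^*$.} As long as $\|r-\iota r_k\|\le|\beta|g$, Lemma \ref{casc} gives $\|r\|\le v^C|\beta|g\le v^C\delta$. Hence
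\[
\|(r-\iota r_k)(t)\|\le v^C\eta g(t)+v^C\int_{\tau_+}^t\frac{g(t)}{g(t')}\big(|\beta|g(t')\big)^{1.9}dt'\le v^C\delta^{1/2}|\beta|g(t).
\]
Since $B$ is large, this closes the continuity argument. At time $\tau^*$ we therefore have $\|r-\iota r_k\|\le v^C\delta^{3/2}$. Interpolating with the $\Sigma$ bound, we also have $\|\J x|r|^2\|_1\le v^C\delta^{1.4}$. Consequently
\[
\big\|\J x\big(|\tilde w(\tau^*)|^2-|U_k^*|^2-\iota\sigma_k\big)\big\|_1\le v^C\delta^{1.4}.
\]

\emph{Step 4: up to the time $t_k+h_k$.} The gradient of $|w|^2$ and the current of $w$ have $L^1$ norms at most $v^C$. Mollifying the continuity equation at scale $h_k^{1/2}$ shows that $\||w(t)|^2-|w(\tau^*)|^2\|_1\le v^Ch_k^{1/2}$ for $|t-t_k|\le h_k$. Undoing the translation by $q$, and passing from $w_{k,k+1}$ to $w_{k,k}$, changes the density by at most $v^C/N$ in $L^1$. All these densities have third moments at most $v^C$. So in $L^1(\J x\,dx)$ the total change is at most $v^Ch_k^{1/3}\le\delta^2$. This completes the induction.
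\end{proof}

\subsection{Passage to the limit}
By \eqref{loc}, $\|w_{l,k}\|_\infty\le v_k^C$. So the increments in Lemma \ref{peel} are bounded in $L^2\cap L^3$ by $v_k^CN_k^{-2/3}$, with an extra factor $C_l$ for those without a phase. Also, \eqref{loc} gives $\|w_{l,l}\|_{\mathcal Z}\le v_l^C\J{X_l(t)}^{-1/2}$ and $\|w_{l,l}\|_{H^s}\le v_l^CN_l^{-|s|}$. Summing the increments, we obtain for $l\ge k_0$
\[
\|w_l\|_{L^\infty H^s}\le v_l^CN_l^{-|s|},\qquad\|w_l\|_{L^3\mathcal Z}\le v_l^CN_l^{-1/3}.
\]
These bounds are summable in $l$.

For fixed $l$ and $k$, the functions $w_{l,k}$ are bounded in $L^\infty\Sigma$ uniformly in $n$, and they are equicontinuous in time by their equation. Hence they are precompact in $C([0,T];L^2\cap L^3)$. The increments without a phase are summable, so the same is true of $w_l$. Therefore, along a subsequence, $u_n^\iota$ converges in $C([0,T];H^s)\cap L^3((0,T);\mathcal Z)$.

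The phase factors relating \eqref{SQ} to \eqref{SP} also converge, because $|\int\kappa|u|^2|\le C\|u\|_{\mathcal Z}^2$. The corresponding solutions of \eqref{SP} thus converge to solutions $u^0,u^1$ with the same datum $u_0$. By Theorem \ref{thm1}, each approximating solution is itself a limit in $C([0,T];L^2)$ of solutions with Schwartz data. This proves (1).

Finally, fix $k\ge k_0$, and let $\Pi$ be the Fourier projection onto $|\xi-\xi_k|\le N_k/4$. Apply \eqref{loc} and Lemma \ref{peel} to $w_{l,\max(l,k)}$ for each $l$. This gives $\|\Pi u_n^\iota-e^{i\theta}w_{k,k}\|\le1/N_k$. By Proposition \ref{trans} and Lemma \ref{casc}, the densities $|w_{k,k}(t_k)|^2$ for $\iota=0$ and $\iota=1$ differ by at least $\delta_k/2$ in $L^1$. Hence, for all $\theta\in\R$ and all $n>k$,
\[
\big\|\Pi\big(u_n^1(t_k)-e^{i\theta}u_n^0(t_k)\big)\big\|\ge v_k^{-C}\delta_k-2/N_k>0 .
\]
Since $\Pi$ is bounded from $H^s$ to $L^2$, this inequality survives in the limit. This proves (2). \qed

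\appendix
\section{Estimates on the Poisson term}\label{sA}
\begin{lemma}
Let $\sigma\in L^1$ and $E=\frac1{2\pi}\int y\J y^{-2}\sigma\,dy$. Then
\begin{align}
\|(Q\sigma)f\|&\le C\|\sigma\|_1\|f\|^{0.9}\|f\|_{\Sigma^1}^{0.1},\label{A1}\\
\|(Q\sigma)f\|&\le C\|\J y^{-1}\sigma\|_1\|f\|_\Sigma,\label{A2}\\
\|(Q\sigma-E\cdot x)f\|&\le C\|\J y^{-1.85}\sigma\|_1\|f\|_\Sigma .\label{A3}
\end{align}
If $\|\J{p-\xi_j}^{1.9}w_j\|\le1$ for $j=1,2$ and $|\xi_1-\xi_2|\ge N\ge1$, then there is a constant $c$ such that
\begin{equation}\label{A4}
\|(Q[w_1\bar w_2]-c)f\|\le CN^{-1.9}\|f\|_\Sigma .
\end{equation}
Finally, for $S>0$ and $z\in\R^2$,
\begin{equation}\label{A5}
\int_{-S}^S\log|z-ae_1|\,da=2S\log S-2S+\pi|z_2|+O(|z|^2/S).
\end{equation}
\end{lemma}
\begin{proof}
Estimate \eqref{A1} follows from $|Q\sigma|\le\|\sigma\|_1\log(1+|x|)+|\kappa|*|\sigma|$ and the inequalities of H\"older and Gagliardo--Nirenberg.

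For \eqref{A3}, it suffices by Minkowski's inequality to treat a point mass at $y$, and we may assume $|y|\ge2$. The function
\[
\log\frac{|x-y|}{\J y}+\frac{x\cdot y}{\J y^2}
\]
is $O(\J x^2/|y|^2)$ for $|x|\le|y|/2$. For $|x|\ge|y|/2$ it is
\[
O\big(\log\J y+|x|/|y|\big)+\mathbf 1_{|x-y|\le1}\log|x-y| .
\]
Apart from the last term, it is therefore $O(\J x^{1.9}\J y^{-1.85})$. The last term contributes at most $C\|f\|_{L^2(|x-y|\le1)}^{0.99}\|f\|_\infty^{0.01}\le C\J y^{-1.85}\|f\|_\Sigma$. This proves \eqref{A3}, and \eqref{A2} follows from it.

For \eqref{A4}, truncate $w_j$ to the frequencies $|\xi-\xi_j|\le N/4$. This changes $w_1\bar w_2$ by $O(N^{-1.9})$ in $L^1$, which \eqref{A1} handles. The truncated product is bounded in $L^2$ and has frequencies at least $N/2$. Its potential is therefore a constant plus $O(N^{-2})$ in $L^2$, and $\|f\|_\infty\le C\|f\|_\Sigma$.

By scaling, it suffices to prove \eqref{A5} for $S=1$. For $z_1=0$ the integral equals $\log(1+z_2^2)-2+2|z_2|\arctan(1/|z_2|)$. A shift by $|z_1|\le\frac12$ changes it by $O(z_1^2)$. For $|z|\ge\frac12$ the claim is trivial.
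\end{proof}

\end{document}
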